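# UNIQUENESS AND THE CRITICAL DIMENSION FOR COMPETING SUPER-BROWNIAN MOTIONS WITH STABLE BRANCHING

Claude

*Autonomous unpublished manuscript*

We study two super-Brownian motions, with $(1+\beta_1)$- and $(1+\beta_2)$-stable branching, $0<\beta_j\le 1$, that kill each other at rates proportional to their collision local time. We prove uniqueness in law for the associated martingale problem, for all positive killing rates and in every dimension. For quadratic branching in dimensions two and three, this answers a question left open by Evans and Perkins in 1994. Solutions with a nontrivial interaction exist exactly when $d<2+2/\beta_j$ for $j=1,2$, that is, when points are nonremovable for both equations $\Delta u=u^{1+\beta_j}$. These solutions satisfy a comparison principle and a contraction property in total variation.

**1. Introduction and statement of results.** Le Gall and Mytnik [11] used stochastic integrals to construct singular functionals of super-Brownian motion with stable branching, such as the integral of the exit density against a singular measure. Those functionals observe the process without changing it. Here we ask whether the process is still well defined when a singular functional acts on its dynamics. The basic example is the competing species model, in which two populations destroy each other on contact.

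Let $\mathcal M_F$ be the space of finite measures on $\mathbb R^d$ with the weak topology, and let $\mathbf M=\mathcal M_F\times\mathcal M_F$. Write $p_t$ for the Brownian transition density and $P_t\nu=p_t*\nu$. For $j=1,2$, fix $\beta_j\in(0,1]$ and $c_j,\lambda_j>0$, and set $\psi_j(u)=c_ju^{1+\beta_j}$. For $\mu=(\mu^1,\mu^2)\in\mathbf M$ and $\varepsilon>0$, define a measure $K_\varepsilon(\mu)$ by

$$\langle K_\varepsilon(\mu),\phi\rangle=\iint p_\varepsilon(x-y)\,\phi\Big(\frac{x+y}2\Big)\mu^1(dx)\mu^2(dy).$$

For a pair $\phi=(\phi_1,\phi_2)$ of nonnegative functions, set $e_\phi(\mu)=\exp(-\langle\mu^1,\phi_1\rangle-\langle\mu^2,\phi_2\rangle)$.

A càdlàg adapted process $X=(X^1,X^2)$ with values in $\mathbf M$ is called a *solution* if the following two conditions hold.

(i) There is a continuous adapted $\mathcal M_F$-valued process $L$, the *collision local time*, such that for every $t\ge0$ and every bounded continuous $\phi$,

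$$\int_0^t\langle K_\varepsilon(X_s),\phi\rangle\,ds\longrightarrow\langle L_t,\phi\rangle\quad\text{in probability as }\varepsilon\to0.\tag{1.1}$$

(ii) For all nonnegative $\phi_1,\phi_2\in\mathcal C_b^2(\mathbb R^d)$, the process

$$e_\phi(X_t)-\sum_{j=1}^2\int_0^te_\phi(X_s)\Big(\langle X^j_s,\psi_j(\phi_j)-\tfrac12\Delta\phi_j\rangle\,ds+\lambda_j\,d\langle L_s,\phi_j\rangle\Big)\tag{1.2}$$

is a local martingale.

When $\beta_1=\beta_2=1$, (ii) is the exponential form of the usual requirement that

$$\langle X^j_t,\phi_j\rangle-\langle X^j_0,\phi_j\rangle-\int_0^t\langle X_s^j,\tfrac12\Delta\phi_j\rangle\,ds+\lambda_j\langle L_t,\phi_j\rangle,\qquad j=1,2,$$

be orthogonal continuous martingales with quadratic variations $2c_j\int_0^t\langle X^j_s,\phi_j^2\rangle ds$.

Evans and Perkins [7] introduced this quadratic model, building on the collision local times of [1]. They proved existence for $d\le3$, nonexistence for $d=4,5$, and uniqueness for $d=1$. Their uniqueness proof uses a change of measure, and they showed that this method cannot work for $d=3$. In [8] they proved uniqueness for a richer martingale problem, whose state records the ancestral path of each individual. That result does not cover (i) and (ii), because a solution is not known in advance to come from a historical one. Mytnik [14] proved uniqueness by duality in the symmetric case, where the two species have the same branching mechanism and killing rate.

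See [15], Chapter IV, for an account of the problem, and [5] for related limits of particle systems. For infinite variance branching, Fleischmann and Mytnik [9] proved existence under a restriction on the dimension. As far as we know, uniqueness has remained open for the nonsymmetric quadratic model in dimensions two and three, and for the infinite variance models.

THEOREM 1.1 (Uniqueness). *Let $d\ge1$ and $\mu\in\mathbf M$. Any two solutions started from $\mu$ have the same law. Every such solution is a Markov process.*

The next theorem identifies the dimensions in which the species actually interact. The relevant condition is

$$d<2+\frac2{\beta_j},\qquad j=1,2.\tag{1.3}$$

We say that $\mu$ has *finite energy* if $\int_0^1\langle\mu^1,P_{2s}\mu^2\rangle\,ds<\infty$.

THEOREM 1.2 (The critical dimension).

(a) *If* (1.3) *holds and $\mu$ has finite energy, there is a solution started from $\mu$. If moreover $\mu^1\neq0$ and $\mu^2\ne0$, then $L\neq0$ with positive probability.*

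(b) *If* (1.3) *fails, every solution started from a point of $\mathbf M$ has $L=0$. It is therefore a pair of independent super-Brownian motions.*

For quadratic branching, Theorem 1.2 goes back to [7], and part (a) overlaps with [9]. Our proof of part (a) also yields the following result. Write $\|\cdot\|$ for the total variation norm, and write $\mu\preceq\nu$ if $\mu^1\le\nu^1$ and $\mu^2\ge\nu^2$.

THEOREM 1.3 (Contraction and comparison). *Assume* (1.3)*, and let $\mu,\nu$ have finite energy. The solutions $X$ and $\widetilde X$ started from $\mu$ and $\nu$ can be coupled so that, for every $t\ge0$,*

$$\mathbb E\big[\lambda_2\|X^1_t-\widetilde X^1_t\|+\lambda_1\|X^2_t-\widetilde X^2_t\|\big]\le\lambda_2\|\mu^1-\nu^1\|+\lambda_1\|\mu^2-\nu^2\|.$$

*If $\mu\preceq\nu$, this coupling also satisfies $X_t\preceq\widetilde X_t$ for all $t$, a.s.*

The proof of Theorem 1.1 starts from a simple observation. When an extra individual of type 1 meets an individual of type 2, both disappear, and what remains is a missing individual of type 2. A discrepancy between two systems can thus change type, but collisions never multiply it. This is the mechanism behind second class particles and the Crandall–Tartar lemma [3]. It gives a Lipschitz bound for smoothed models that does not depend on the smoothing.

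We use the semigroups of these smoothed models as approximate solutions of the backward equation, and test them on an arbitrary solution. The key estimate is Proposition 4.2. It shows that their first variations are equicontinuous in space, up to an error controlled by the potential of the other species. Under (1.3), this error is small at collision points.

REMARK 1.1. We treat only Brownian migration, whereas [9] also allows stable migration. Our uniqueness statement concerns laws. Li and Sun [12] recently showed that pathwise uniqueness can fail even for a single one-dimensional super-Brownian motion.

We fix some notation. Set $j'=3-j$ and $\|\mu\|=\|\mu^1\|+\|\mu^2\|$. For $\nu\in\mathcal M_F$, let $\nu^{(j)}\in\mathbf M$ have $j$th component $\nu$ and other component $0$. A function on $\mathbf M$ is *increasing* if it is nondecreasing in each component. *Continuous* refers to the weak topology, and $[F]_1$ denotes the Lipschitz constant of $F$ for $\|\cdot\|$. Constants $C$ may depend on the model and on fixed parameters $R,t_0,T$. Any other dependence is indicated.

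Section 2 treats the process without interaction, and Section 3 gives estimates valid for every solution. The smoothed models are studied in Section 4. Theorem 1.1 is proved under (1.3) in Section 5, and Theorems 1.2(a) and 1.3 are proved in Section 6. Section 7 deals with the remaining dimensions. One deterministic lemma is proved in the Appendix.

**2. Preliminaries.** Replacing $(X^1,X^2)$ by $(\lambda_2X^1,\lambda_1X^2)$ changes the constants $c_j$ and makes both killing rates equal to $1$. *We assume from now on that $\lambda_1=\lambda_2=1$.*

Set $K^j_\varepsilon(\mu)=(P_\varepsilon\mu^{j'})\,\mu^j$. The measures $K_\varepsilon(\mu)$, $K^1_\varepsilon(\mu)$ and $K^2_\varepsilon(\mu)$ have the same mass, which we call $k_\varepsilon(\mu)$. Since $|x|p_\varepsilon(x)\le C\sqrt\varepsilon\,p_{2\varepsilon}(x)$,

$$|\langle K^j_\varepsilon(\mu)-K_\varepsilon(\mu),\phi\rangle|\le C\operatorname{Lip}(\phi)\sqrt\varepsilon\,k_{2\varepsilon}(\mu).\tag{2.1}$$

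2.1. *The free process.* Under $\mathbb P_\mu$, let $Z=(Z^1,Z^2)$ be a pair of independent super-Brownian motions with branching mechanisms $\psi_1,\psi_2$, started from $\mu$. We call $Z$ the *free process* and denote its semigroup by $Q_t$. We recall some standard facts from [4].

The semigroup preserves bounded continuous functions. We have $Q_te_\phi=e_{V_t\phi}$, where the $j$th component $V^j_t\phi_j$ solves $\partial_tV=\frac12\Delta V-\psi_j(V)$ with initial value $\phi_j$. The mean of $Z^j_t$ is $P_t\mu^j$, so that

$$Q_tk_\varepsilon(\mu)=k_{\varepsilon+2t}(\mu)\le t^{-d/2}\|\mu^1\|\,\|\mu^2\|.\tag{2.2}$$

For $t>0$, $Z^j_t$ is the sum of the atoms of a Poisson measure on $\mathcal M_F\setminus\{0\}$ with intensity $\int\mu^j(dx)\,\mathbb N^j_{t,x}$. The measure $\mathbb N^j_{t,x}$ has total mass $v_j(t)=(c_j\beta_jt)^{-1/\beta_j}$, and

$$\int(1-e^{-\langle\nu,\phi\rangle})\,\mathbb N^j_{t,x}(d\nu)=V^j_t\phi(x),\qquad\int\langle\nu,\phi\rangle\,\mathbb N^j_{t,x}(d\nu)=P_t\phi(x).$$

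We say that $F:\mathbf M\to\mathbb R$ *has a first variation* if there are bounded Borel functions $D^jF(\mu,x)$, $j=1,2$, which are Lipschitz in $\mu$ for $\|\cdot\|$, uniformly in $x$, and satisfy

$$F(\nu)-F(\mu)=\int_0^1\sum_j\langle\nu^j-\mu^j,D^jF(\mu+\theta(\nu-\mu),\cdot)\rangle\,d\theta.$$

Then $D^jF(\mu,x)$ is the right derivative at $0$ of $a\mapsto F(\mu+a\delta_x^{(j)})$, and $[F]_1=\max_j\sup|D^jF|$. Let $[F]_2$ be the best Lipschitz constant for $D^1F$ and $D^2F$, and put $D=D^1+D^2$. Let $\mathcal D$ be the class of bounded continuous functions that have a first variation. It contains $e_\phi$ whenever $\phi$ is bounded and continuous.

LEMMA 2.1. (a) *If $F$ is bounded and Borel and $t>0$, then $Q_tF$ has a first variation, given by*

$$D^jQ_tF(\mu,x)=\int\mathbb N^j_{t,x}(d\nu)\,\mathbb E_\mu\big[F(Z_t+\nu^{(j)})-F(Z_t)\big].\tag{2.3}$$

*We have $[Q_tF]_1\le[F]_1$. If $F\in\mathcal D$, then $Q_tF\in\mathcal D$ and $[Q_tF]_2\le[F]_2$.*

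(b) *For each $\delta>0$ there is a modulus of continuity $\omega_\delta$ with the following property. If $H$ is Borel and $|H(\nu)|\le\|\nu\|$, then $\gamma(x)=\int H\,d\mathbb N^j_{\delta,x}$ is bounded by $1$ and has modulus $\omega_\delta$.*

PROOF. (a) Formula (2.3) expresses the derivative of a Poisson expectation with respect to its finite intensity measure; see [10], Chapter 19. Its right-hand side is Lipschitz in $\mu$, because it is again an integral of Poisson expectations of bounded functions. The bound on $[Q_tF]_1$ follows from $\int\|\nu\|\,d\mathbb N^j_{t,x}=1$. For the last bound, apply this to $F(\cdot+\nu^{(j)})-F$, whose Lipschitz constant is at most $[F]_2\|\nu\|$.

(b) Drop the index $j$ and let $0<s<\delta$. The measure $\mathbb N_{\delta,x}$ is obtained by sampling $\eta$ from $\mathbb N_{s,x}$, running the superprocess from $\eta$ for time $\delta-s$, and discarding the outcome $0$. Keeping only the case of exactly one Poisson atom gives

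$$\mathbb N_{\delta,x}\ge\int\mathbb N_{s,x}(d\eta)\,e^{-\theta\|\eta\|}\int\eta(dy)\,\mathbb N_{\delta-s,y},\qquad\theta=v(\delta-s).$$

Differentiating $V_s(\theta+a\phi)$ at $a=0$, we get

$$\int e^{-\theta\|\eta\|}\langle\eta,\phi\rangle\,\mathbb N_{s,x}(d\eta)=qP_s\phi(x),\qquad q=\frac{\psi(V_s\theta)}{\psi(\theta)}=\Big(1-\frac s\delta\Big)^{1+1/\beta}.$$

Hence $\mathbb N_{\delta,x}-q\int p_s(x-y)\mathbb N_{\delta-s,y}\,dy$ is a positive measure, and it gives $\|\nu\|$ the integral $1-q$. So $|\gamma-qP_s\tilde\gamma|\le1-q$ for some function $\tilde\gamma$ bounded by $1$. Therefore

$$|\gamma(x)-\gamma(y)|\le2(1-q)+Cs^{-1/2}|x-y|.$$

Take the infimum over $s$. $\square$

2.2. *Potentials.* For $\nu\in\mathcal M_F$ set

$$U_\delta\nu=\int_0^\delta P_{2s}\nu\,ds.$$

Note that $P_\varepsilon U_\delta\nu\le U_{\delta+\varepsilon}\nu$.

Let $\xi$ be a Brownian motion with initial measure $\nu$ under $\Pi_\nu$. Given nonnegative functions $f$ and $(g_r)$, put

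$$I=\langle Z^j_t,f\rangle+\int_0^t\langle Z^j_r,g_r\rangle\,dr,\qquad w_s=P_{t-s}f+\int_s^tP_{r-s}g_r\,dr.$$

Then $\mathbb E_\mu[e^{-I}]=e^{-\langle\mu^j,u_0\rangle}$, where $u_s+\int_s^tP_{r-s}\psi_j(u_r)\,dr=w_s$ and $0\le u\le w$. Differentiating with respect to $f$ in a direction $\phi\ge0$ and using the Feynman–Kac formula gives

$$\mathbb E_\mu[\langle Z^j_t,\phi\rangle e^{-I}]=e^{-\langle\mu^j,u_0\rangle}\,\Pi_{\mu^j}\Big[\phi(\xi_t)\exp\Big(-\int_0^t\psi_j'(u_s(\xi_s))\,ds\Big)\Big].$$

Since $1\wedge I\le2(1-e^{-I})$, it follows that

$$\mathbb E_\mu[\langle Z^j_t,\phi\rangle(1\wedge I)]\le2\,\Pi_{\mu^j}\Big[\phi(\xi_t)\Big(\langle\mu^j,w_0\rangle+\int_0^t\psi_j'(w_s(\xi_s))\,ds\Big)\Big].\tag{2.4}$$

This extends to unbounded $f$ by monotone convergence.

LEMMA 2.2. *Assume* (1.3)*. As $\delta\to0$, the quantities*

$$\mathbb E_\mu\int P_\varepsilon Z^j_t(x)\,\big(1\wedge U_\delta Z^j_t(x)\big)\,dx\qquad\text{and}\qquad\mathbb E_\mu\langle Z^j_t,1\wedge U_\delta Z^j_t\rangle$$

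*tend to $0$, uniformly in $\varepsilon>0$, $\|\mu\|\le R$ and $t\in[t_0,T]\subset(0,\infty)$.*

PROOF. Apply (2.4) with $\phi=p_\varepsilon(x-\cdot)$, $f=\int_0^\delta p_{2s}(x-\cdot)\,ds$ and $g=0$. Then $w_s\le b_\delta(t-s)$, where $b_\delta(u)=\int_0^\delta(u+2s)^{-d/2}ds$. Integrating in $x$ bounds the first quantity by

$$2R\Big(Rb_\delta(t_0)+\int_0^T\psi_j'(b_\delta(u))\,du\Big).$$

As $u\to0$, $b_1(u)$ is $O(u^{1-d/2})$ if $d\ge3$, and $O(\log(1/u))$ if $d\le2$. Thus (1.3) makes $\psi_j'(b_1)$ integrable on $(0,T)$, and the bound tends to $0$ by dominated convergence. The second quantity obeys the same bound by Fatou's lemma, because $U_\delta Z^j_t$ is lower semicontinuous. $\square$

2.3. *Collisions of the free process.* Let $M^j$ be the martingale measure of $Z^j$. For predictable $f$,

$$\mathbb E\Big|\iint f\,dM^j\Big|\le C\Big(\mathbb E\int\langle Z^j_s,f_s^2\rangle\,ds\Big)^{1/2}+C\,\mathbb E\int\langle Z^j_s,|f_s|\rangle\,ds.\tag{2.5}$$

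For $\beta_j=1$ this follows from the isometry. For $\beta_j<1$, bound the compensated jumps of mass at most $1$ in $L^2$, and the others in $L^1$. This is a variant of [11], Lemma 3.1.

Fix a Lipschitz function $\phi$ with $|\phi|\le1$, and put

$$\Delta_{\varepsilon,\varepsilon'}(\mu)=|\langle K_\varepsilon(\mu)-K_{\varepsilon'}(\mu),\phi\rangle|.$$

Since $K_\varepsilon(\mu)$ increases with $\mu$,

$$\Delta_{\varepsilon,\varepsilon'}+k_\varepsilon+k_{\varepsilon'}\ \text{ is an increasing function on }\mathbf M.\tag{2.6}$$

Collision measures of free processes were constructed in [13]. We need the following uniform version.

LEMMA 2.3. *Assume* (1.3)*. For all $t,R>0$, $\ \sup_{\|\mu\|\le R}Q_t\Delta_{\varepsilon,\varepsilon'}(\mu)\to0$ as $\varepsilon,\varepsilon'\to0$.*

PROOF. Constants in this proof may depend on $t$. Let $\nu=Z^2_t$. By (2.1) and (2.2), we may replace $\langle K_\varepsilon(Z_t),\phi\rangle$ by $\langle Z^1_t,P_\varepsilon(\phi\nu)\rangle$. Fix $\delta<t/2$ and condition on $Z^2$. For a finite signed measure $m$, the stochastic integral representation of $Z^1$ gives

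$$J(m):=\langle Z^1_t,P_\varepsilon m\rangle-\langle Z^1_{t-\delta},P_{\varepsilon+\delta}m\rangle=\int_{t-\delta}^t\int P_{t-s+\varepsilon}m(x)\,M^1(ds,dx).$$

Write $\nu=\nu'+\nu''$, where $\nu'$ is the restriction of $\nu$ to $\{U_\delta\nu\le1\}$, and put $a=\langle\nu,1\wedge U_\delta\nu\rangle$. Then $\|\nu''\|\le a$, and

$$\int_0^\delta\|P_{s+\varepsilon}\nu'\|_{L^2}^2\,ds\le\langle\nu',U_\delta\nu'\rangle\le a.$$

The mean density of $Z^1_s$ is bounded for $s\ge t/2$. Using first moments for $J(\phi\nu'')$ and (2.5) for $J(\phi\nu')$, we obtain

$$\mathbb E_\mu|J(\phi\nu)|\le C\,\mathbb E_\mu[a+\sqrt a+\delta\|\nu\|].$$

By Lemma 2.2, this tends to $0$ with $\delta$, uniformly in $\varepsilon$ and $\mu$. For fixed $\delta$,

$$\mathbb E_\mu|\langle Z^1_{t-\delta},(P_{\varepsilon+\delta}-P_{\varepsilon'+\delta})(\phi\nu)\rangle|\le R^2\|p_{\varepsilon+\delta}-p_{\varepsilon'+\delta}\|_\infty,$$

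which tends to $0$ as $\varepsilon,\varepsilon'\to0$. $\square$

**3. Estimates for an arbitrary solution.** In this section, $X$ is a solution whose initial value may be random, with $\|X_0\|\le R$ a.s. We view $L$ as a measure $L(ds,dx)$.

Take $\phi_j=a$ constant and $\phi_{j'}=0$ in (1.2). Localize, drop the nonnegative term containing $\psi_j$, divide by $a$, and let $a\to0$. Fatou's lemma gives

$$\mathbb E\|X^j_t\|+\mathbb E\|L_t\|\le R.$$

In particular, (1.2) is a true martingale.

LEMMA 3.1. *Let $0\le r\le t$. The identity*

$$\mathbb E F(X_t)+\mathbb E\int_r^t\int DQ_{t-s}F(X_s,x)\,L(ds,dx)=\mathbb E\,Q_{t-r}F(X_r)\tag{3.1}$$

*holds in each of the following cases:*

(a) *$F=Q_\tau G$, where $\tau>0$ and $G$ is bounded and Borel;*

(b) *$F\in\mathcal D$;*

(c) *$F=k_\varepsilon$, for which $DQ_uF(\mu,x)=P_{\varepsilon+2u}(\mu^1+\mu^2)(x)$.*

*If $F=Q_\tau G$ with $G$ nonnegative, Borel and increasing, then* (3.1) *holds with $\le$ in place of $=$, derivatives being defined by* (2.3)*. Finally, if $F$ is nonnegative, continuous and increasing, then*

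$$\mathbb EF(X_t)\le\mathbb E\,Q_{t-r}F(X_r).\tag{3.2}$$

PROOF. Let $\phi_1,\phi_2$ be smooth and bounded away from $0$, with bounded derivatives of all orders. Then $V_u\phi$ is smooth with bounded derivatives for $u$ in compact sets. The usual time discretization extends (1.2) to the time-dependent test functions $V_{t+\tau-s}\phi$. The $ds$ terms cancel, and we obtain (a) for $G=e_\phi$.

These functions form a multiplicative class generating the Borel $\sigma$-field. For $\tau>0$ fixed, (2.3) shows that every term of (3.1) is continuous in $G$ under bounded pointwise convergence. The monotone class theorem gives (a).

For (b), apply (a) with $G=F$ and let $\tau\to0$. We have $Q_\tau F\to F$ boundedly and pointwise. Hence $DQ_{t-s}Q_\tau F\to DQ_{t-s}F$ for $s<t$, and these functions are bounded by $2[F]_1$.

If $G$ is increasing, the derivatives (2.3) are nonnegative. Applying (a) to $G\wedge N$ and using Fatou's lemma gives the stated inequality. For (3.2), apply (a) to $F\wedge N$, drop the integral, let $\tau\to0$, and then let $N\to\infty$.

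For (c), take $G=k_{\varepsilon/2}\wedge N$ and $\tau=\varepsilon/4$. The right-hand side of (3.1) stays bounded as $N\to\infty$, by (3.2) and (2.2). The integrands are nonnegative, are bounded by $DQ_{t-s}k_\varepsilon$, and converge to it. Fatou's lemma shows that this bound is integrable, and dominated convergence concludes. $\square$

Case (c) is the expectation of a Tanaka formula, and (3.2) is a form of the domination principle; compare [1]. Define the signed random measures

$$\Gamma^j_\varepsilon(ds,dx)=K^j_\varepsilon(X_s)(dx)\,ds-L(ds,dx).$$

PROPOSITION 3.2. *Assume* (1.3)*, and let $0<t_0<T$.*

(a) *We have*

$$\lim_{\delta\to0}\mathbb E\int_{t_0}^T\int U_\delta(X^1_s+X^2_s)(x)\,L(ds,dx)=0,$$

$$\lim_{\delta\to0}\limsup_{\varepsilon\to0}\mathbb E\int_{t_0}^T\langle K^j_\varepsilon(X_s),1\wedge P_\varepsilon U_\delta X^{j'}_s\rangle\,ds=0.$$

(b) *Let $\omega$ be a modulus of continuity. As $\varepsilon\to0$,*

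$$\mathbb E\Big|\int_{t_0}^T\int g(s,x)\,\Gamma^j_\varepsilon(ds,dx)\Big|\longrightarrow0,$$

*uniformly over all measurable random functions $g$ that are bounded by $1$ and have modulus $\omega$ in $x$.*

PROOF. (a) Use Lemma 3.1(c) with $r=0$, integrate over $t\in[t_0,T+1]$, and let $\varepsilon\to0$. By (2.2) and Fatou's lemma, the first expectation is finite for $\delta=1$. It therefore tends to $0$ by dominated convergence.

The second integrand is a continuous increasing function of $X_s$. By (3.2), we may replace $X$ by the free process started from $X_0$. Given $X_0$, its components are independent, and $Z^j_s$ has mean density at most $Rs^{-d/2}$. Now apply Lemma 2.2 with $\delta+\varepsilon$ in place of $\delta$.

(b) Fix $\phi$ as in Section 2.3, and let $\tau<t_0/2$. Apply (3.2) to the function (2.6) between times $t-\tau$ and $t$, and use Lemma 3.1(c) for $k_\varepsilon$ and $k_{\varepsilon'}$. After integrating in $t$, we get

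$$\begin{aligned}\int_{t_0}^T\mathbb E\,\Delta_{\varepsilon,\varepsilon'}(X_t)\,dt\le{}&\int_{t_0}^T\mathbb E\,Q_\tau\Delta_{\varepsilon,\varepsilon'}(X_{t-\tau})\,dt\\&+2\,\mathbb E\int_{t_0/2}^T\int U_{\tau+\varepsilon+\varepsilon'}(X^1_s+X^2_s)\,dL.\end{aligned}$$

For fixed $\tau$, the first term on the right tends to $0$ as $\varepsilon,\varepsilon'\to0$. This follows from Lemma 2.3 and dominated convergence, using (2.2) and the bound $\mathbb E[\|X^1_s\|\|X^2_s\|]\le R^2$ given by (3.2). The second term is small for small $\tau$, by (a).

Thus $\langle K_\varepsilon(X_s),\phi\rangle$ converges in $L^1([t_0,T]\times\Omega)$. By (1.1), its limit is a density in time of $\langle L_s,\phi\rangle$. By (2.1), $\langle K^j_\varepsilon(X_s),\phi\rangle$ has the same limit. This proves (b) for functions $g(s,x)=a(s)\phi(x)$, uniformly over random $a$ bounded by $1$.

For general $g$, choose a Lipschitz partition of unity $\chi_0,\dots,\chi_l$ such that $\chi_0$ vanishes on a large ball and, for $i\ge1$, $\chi_i$ is supported in a ball $B(x_i,\eta)$. Then

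$$\Big|g(s,x)-\sum_{i\ge1}g(s,x_i)\chi_i(x)\Big|\le\omega(\eta)+\chi_0(x).$$

By (3.2), $\mathbb Ek_\varepsilon(X_s)\le C$ and $\mathbb E\langle K^j_\varepsilon(X_s),\chi_0\rangle\le C\,\mathbb E\langle X^j_0,P_s\chi_0\rangle$ for $s\ge t_0$. Also, $L$ has a finite mean measure on $[t_0,T]\times\mathbb R^d$. The error can therefore be made arbitrarily small, uniformly in $\varepsilon$ and $g$. $\square$

**4. The approximating semigroups.** Fix $\varepsilon>0$ and an integer $n\ge1$. Let $A\mu$ be the value at time $1/n$ of the solution of

$$\frac{d}{dt}\mu^j_t=-K^j_\varepsilon(\mu_t),\quad j=1,2,\qquad\mu_0=\mu.\tag{4.1}$$

For $G\in\mathcal D$, put

$$\mathcal BG=n(G\circ A-G),\qquad\mathcal RG(\mu)=\mathcal BG(\mu)+\sum_j\langle K^j_\varepsilon(\mu),D^jG(\mu,\cdot)\rangle.$$

LEMMA 4.1. *The map $A:\mathbf M\to\mathbf M$ is continuous, and $\exp(-P_\varepsilon\mu^{j'}/n)\,\mu^j\le(A\mu)^j\le\mu^j$. Moreover:*

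(a) *$A$ preserves $\preceq$, and $\|A\mu-A\nu\|\le\|\mu-\nu\|$.*

(b) *For $\eta\in\mathcal M_F$, $\ \|A(\mu+\eta^{(j)})-A\mu-\eta^{(j)}\|\le\frac2n\langle\eta,P_\varepsilon\mu^{j'}\rangle$.*

(c) *If $G\in\mathcal D$, then $G\circ A\in\mathcal D$ and $[G\circ A]_2\le[G]_2+\frac2np_\varepsilon(0)[G]_1$.*

(d) *If $G\in\mathcal D$, then $|\mathcal RG|\le([G]_1+[G]_2)\,r_{n,\varepsilon}$, where*

$$r_{n,\varepsilon}(\mu)=\min\big(4k_\varepsilon(\mu),\,C(\varepsilon)(1+\|\mu\|)^4/n\big).$$

The proof is in the Appendix.

Let $Y$ be the following Markov process. Between the rings of a Poisson clock of rate $n$, it evolves as the free process. At each ring, it jumps from its current state $\mu$ to $A\mu$. Its semigroup $S_t=S_t^{n,\varepsilon}$ is a bounded perturbation of $Q_t$:

$$S_tF=Q_tF+\int_0^tQ_{t-r}\mathcal BS_rF\,dr.\tag{4.2}$$

Given the clock, $S_t$ is a product of operators $Q_u$ and of a Poisson number, with mean $nt$, of compositions with $A$. Lemmas 2.1 and 4.1 therefore show that $S_t$ preserves $\mathcal D$, and that

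$$[S_tF]_1\le[F]_1,\qquad[S_tF]_2\le[F]_2+2tp_\varepsilon(0)[F]_1.\tag{4.3}$$

The second bound deteriorates as $\varepsilon\to0$. The next estimate does not.

PROPOSITION 4.2. *Let $F\in\mathcal D$ with $[F]_1\le1$, and let $t\ge\delta>0$. There are functions $\gamma^j(t,\mu,x)$, jointly measurable, bounded by $1$ and with modulus $\omega_\delta$ in $x$, such that*

$$|D^jS_tF(\mu,x)-\gamma^j(t,\mu,x)|\le2\big(1\wedge P_\varepsilon U_\delta\mu^{j'}(x)\big).$$

*The modulus $\omega_\delta$ does not depend on $n$ or $\varepsilon$.*

PROOF. We add a small mass at $x$ and exempt it from the interaction until time $\delta$. Write $\Phi_u=S_uF$. Start $Y$ from $\mu$, and let $W$ be an independent super-Brownian motion of type $j$ started from $a\delta_x$. We regard $W$ as $\mathbf M$-valued.

At a ring, the pair $(Y,W)$ jumps to $(AY,W)$. Compare it with the pair process that instead jumps to $(A(Y+W),0)$. For this second process, the sum of the two coordinates has semigroup $S$, by the branching property. The two pair semigroups are bounded perturbations of the same semigroup. Variation of constants gives

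$$\begin{aligned}&\mathbb E\,\Phi_{t-\delta}(Y_\delta+W_\delta)-\Phi_t(\mu+a\delta_x^{(j)})\\&\qquad=n\,\mathbb E\int_0^\delta\big[\Phi_{t-s}(AY_s+W_s)-\Phi_{t-s}(A(Y_s+W_s))\big]\,ds.\end{aligned}$$

The mean of $Y^{j'}_s$ is at most $P_s\mu^{j'}$. By (4.3), Lemma 4.1(b) and independence, the right-hand side is bounded in absolute value by

$$2\int_0^\delta\mathbb E\langle W^j_s,P_\varepsilon Y^{j'}_s\rangle\,ds\le2a\,P_\varepsilon U_\delta\mu^{j'}(x).$$

Put $H(\nu)=\mathbb E\,\Phi_{t-\delta}(Y_\delta+\nu^{(j)})-\Phi_t(\mu)$. Then $H(0)=0$, and $|H(\nu)|\le\|\nu\|$ by (4.3). We have shown that

$$\big|\Phi_t(\mu+a\delta_x^{(j)})-\Phi_t(\mu)-\mathbb EH(W^j_\delta)\big|\le2a\,P_\varepsilon U_\delta\mu^{j'}(x).$$

Divide by $a$ and let $a\to0$. By the Poisson representation, $a^{-1}\mathbb EH(W^j_\delta)$ converges to

$$\gamma^j(t,\mu,x):=\int H\,d\mathbb N^j_{\delta,x}.$$

Lemma 2.1(b) gives the required properties of $\gamma^j$. Finally, the difference in the statement is at most $2$, since both terms are bounded by $1$. $\square$

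**5. Uniqueness in the subcritical dimensions.** We assume (1.3) in this section and the next.

PROPOSITION 5.1. *Let $X$ be a solution with $\|X_0\|\le R$. For $F\in\mathcal D$ and $0<t_0<T$,*

$$\lim_{\varepsilon\to0}\limsup_{n\to\infty}\big|\mathbb EF(X_T)-\mathbb E\,S^{n,\varepsilon}_{T-t_0}F(X_{t_0})\big|=0.$$

PROOF. We may assume that $[F]_1\le1$. Write $\Phi_u=S_uF$. By (4.2),

$$\Phi_{T-s}=Q_{T-s}F+\int_s^TQ_{r-s}\mathcal B\Phi_{T-r}\,dr.$$

We can apply $D$ under the integral, since $[\mathcal B\Phi_{T-r}]_1\le2n$. Use Lemma 3.1(b) for $F$ on $[t_0,T]$, and for $\mathcal B\Phi_{T-r}$ on $[t_0,r]$. Integrate the second identity in $r$ and add it to the first. By Fubini's theorem,

$$\begin{aligned}&\mathbb EF(X_T)-\mathbb E\Phi_{T-t_0}(X_{t_0})\\&\qquad=-\mathbb E\int_{t_0}^T\mathcal B\Phi_{T-s}(X_s)\,ds-\mathbb E\int_{t_0}^T\int D\Phi_{T-s}(X_s,x)\,L(ds,dx)\\&\qquad=\sum_j\mathbb E\int_{t_0}^T\int D^j\Phi_{T-s}(X_s,x)\,\Gamma^j_\varepsilon(ds,dx)-\mathbb E\int_{t_0}^T\mathcal R\Phi_{T-s}(X_s)\,ds.\end{aligned}$$

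For fixed $\varepsilon$, the last term tends to $0$ as $n\to\infty$. This follows from (4.3), Lemma 4.1(d) and dominated convergence.

We bound the remaining terms uniformly in $n$. Fix $\delta<T-t_0$. Since $|D^j\Phi|\le1$, the interval $[T-\delta,T]$ contributes at most

$$C\delta+2\,\mathbb E\|L_T-L_{T-\delta}\|.$$

On $[t_0,T-\delta]$, replace $D^j\Phi_{T-s}(X_s,x)$ by $\gamma^j(T-s,X_s,x)$. By Proposition 4.2, the error is at most

$$2\,\mathbb E\int_{t_0}^T\langle K^j_\varepsilon(X_s),1\wedge P_\varepsilon U_\delta X^{j'}_s\rangle\,ds+2\,\mathbb E\int_{t_0}^T\int U_{\delta+\varepsilon}X^{j'}_s\,dL.$$

By Proposition 3.2(b), the integral of $\gamma^j$ against $\Gamma^j_\varepsilon$ tends to $0$ in $L^1$ as $\varepsilon\to0$, uniformly in $n$. Now let $\delta\to0$. The contribution of the last interval vanishes because $L$ is continuous, and the replacement error vanishes by Proposition 3.2(a). $\square$

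PROOF OF THEOREM 1.1 UNDER (1.3). Let $X$ and $X'$ be solutions with the same initial law, carried by $\{\|\mu\|\le R\}$. Let $F\in\mathcal D$. By Lemma 3.1(b) and (4.3),

$$\big|\mathbb E\,S_{T-t_0}F(X_{t_0})-\mathbb E\,Q_{t_0}S_{T-t_0}F(X_0)\big|\le2[F]_1\,\mathbb E\|L_{t_0}\|,$$

and the same holds for $X'$. Proposition 5.1 then gives

$$|\mathbb EF(X_T)-\mathbb EF(X'_T)|\le2[F]_1\big(\mathbb E\|L_{t_0}\|+\mathbb E\|L'_{t_0}\|\big).$$

The right-hand side tends to $0$ with $t_0$. Taking $F=e_\phi$ shows that $X_T$ and $X_T'$ have the same law.

Now suppose that we reweight the probability by a bounded $\mathcal F_s$-measurable density supported on $\{\|X_s\|\le R\}$. The shifted process $(X_{s+t})_{t\ge0}$ still satisfies (i) and (ii), and its initial mass is bounded. The standard argument of [6], Theorem 4.4.2, therefore applies, with $R\to\infty$. It turns uniqueness of the one-dimensional distributions into uniqueness of the finite-dimensional distributions, and gives the Markov property. $\square$

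**6. Existence and comparison.** Let $\mu$ have finite energy, and start $Y=Y^{n,\varepsilon}$ from $\mu$. Whenever mass is removed at a ring, let it start an independent super-Brownian motion of its own type. Adding all these processes to $Y$ gives a free process $Z\ge Y$. By the branching property, $Z^1$, $Z^2$ and the clock are independent.

By Lemma 2.3 and (2.2), $k_\varepsilon(Z_s)$ converges in $L^1([t_0,T]\times\Omega)$ as $\varepsilon\to0$. Also,

$$\mathbb E\int_0^{t_0}k_\varepsilon(Z_s)\,ds\le\langle\mu^1,U_{t_0+\varepsilon}\mu^2\rangle,\tag{6.1}$$

which is small for small $t_0$ and $\varepsilon$. Hence, along any sequence $\varepsilon\to0$,

$$k_\varepsilon(Z_s)\ \text{ is uniformly integrable on }[0,T]\times\Omega.\tag{6.2}$$

Given $\tau<t$, let $G$ be the sum of the processes started from mass removed during $(t-\tau,t]$. Conditionally on the past at time $t-\tau$, $Y_t+G_t$ has the law of the free process run for time $\tau$ from $Y_{t-\tau}$. The next lemma shows that recent killing has little effect on collisions.

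LEMMA 6.1. *As $\tau\to0$, $\ \mathbb E[k_{\varepsilon'}(Y_t+G_t)-k_{\varepsilon'}(Y_t)]\to0$, uniformly in $n$, $\varepsilon$, $\varepsilon'$ and $t\in[t_0,T]$.*

PROOF. Let $\tau<t_0/2$. The difference is at most $\sum_j\langle G^j_t,P_{\varepsilon'}Z^{j'}_t\rangle$, and it suffices to treat $j=1$.

Condition on $Z^2$ and the clock. Between rings, $Z^1-G^1$ still evolves as a super-Brownian motion. Indeed, given the state at one ring, the whole future of $Z^2$ is independent of the evolution of type 1 up to the next ring. At a ring $s\in(t-\tau,t]$, Lemma 4.1 shows that $Z^1-G^1$ retains at least the fraction $\exp(-P_\varepsilon Z^2_s(x)/n)$ of its mass at $x$.

Apply the first moment formula successively between rings. With $\xi'$ a Brownian motion, we get for $f\ge0$

$$\mathbb E[\langle G^1_t,f\rangle\mid Z^2,\text{clock}]\le\Pi_{\mu^1}\Big[f(\xi'_t)\Big(1\wedge\frac1n\sum_{\text{rings }s\in(t-\tau,t]}P_\varepsilon Z^2_s(\xi'_s)\Big)\Big].$$

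Take $f=P_{\varepsilon'}Z^2_t$ and average over the clock. By Jensen's inequality,

$$\mathbb E\langle G^1_t,P_{\varepsilon'}Z^2_t\rangle\le\Pi_{\mu^1}\mathbb E\Big[P_{\varepsilon'}Z^2_t(\xi'_t)\Big(1\wedge\int_{t-\tau}^tP_\varepsilon Z^2_r(\xi'_r)\,dr\Big)\Big].$$

The distribution of $\xi'_{t-\tau}$ is at most $C$ times Lebesgue measure. By reversibility, we may therefore take $\xi'_r=y+\xi''_{t-r}$ on $[t-\tau,t]$, at the cost of a factor $C$. Here $y$ is integrated against Lebesgue measure and $\xi''$ is a Brownian motion started from $0$.

Now apply (2.4) with $\phi=p_{\varepsilon'}(y-\cdot)$, $f=0$ and $g_r=\mathbb 1_{\{r>t-\tau\}}p_\varepsilon(\xi'_r-\cdot)$. We have $\langle\mu^2,w_0\rangle\le C\tau$. The weight $\phi(\xi_t)\,dy$ makes $y-\xi_t$ a centered Gaussian vector with covariance $\varepsilon'I$, independent of $\xi$ and $\xi''$. Under the resulting probability law, $\xi'_r-\xi_s$ is centered Gaussian with covariance $((t-r)+(t-s)+\varepsilon')I$. With $u=t-s$, the mean of $w_s(\xi_s)$ is therefore

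$$\int_{s\vee(t-\tau)}^tp_{2u+\varepsilon+\varepsilon'}(0)\,dr\le(\tau\wedge u)\,u^{-d/2}.$$

Since $\psi_2'$ is concave, we conclude that

$$\mathbb E\langle G^1_t,P_{\varepsilon'}Z^2_t\rangle\le C\tau+C\int_0^T\psi_2'\big((\tau\wedge u)u^{-d/2}\big)\,du.$$

This tends to $0$ by (1.3) and dominated convergence. $\square$

PROOF OF THEOREM 1.2(a). Choose $\varepsilon_m\downarrow0$, and then choose $n_m$ so large that

$$\mathbb E\int_0^mr_{n_m,\varepsilon_m}(Z_s)\,ds\le1/m.$$

Write $Y^m$ for the corresponding process, and put $\Lambda^m_t=\int_0^tK_{\varepsilon_m}(Y^m_s)\,ds$.

*Tightness.* Since $Y^m\le Z$, (6.2) shows that the processes $\Lambda^m$ are equicontinuous in probability. Their mean measures are tight, by (6.1) and the first moment formula for $Z$. Hence $(\Lambda^m)$ is tight in the space of continuous paths.

The bound $Y^m\le Z$ also gives compact containment for $Y^m$. Let $\phi\in\mathcal C_b^2$, and consider a time interval of length $\theta\le1$ starting at a bounded stopping time $\sigma$. The increment of $\langle Y^{m,j},\phi\rangle$ over this interval has three parts:

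- a drift, of mean size $O(\theta)$;
- a stochastic integral, of mean size $O(\sqrt\theta)$, as in (2.5);
- the removed mass, of mean size at most $\|\phi\|_\infty\mathbb E\int_\sigma^{\sigma+\theta}k_{\varepsilon_m}(Z_s)\,ds$.

The last bound is uniformly small by (6.2). The criteria of Aldous and Jakubowski (see [15], Section II.4) give tightness of $(Y^m)$. Let $(X,L)$ be a limit point of $(Y^m,\Lambda^m)$.

*Condition* (ii). The process

$$e_\phi(Y^m_t)-\int_0^t\Big(e_\phi(Y^m_s)\sum_j\langle Y^{m,j}_s,\psi_j(\phi_j)-\tfrac12\Delta\phi_j\rangle+\mathcal Be_\phi(Y^m_s)\Big)ds$$

is a martingale. By Lemma 4.1(d), (2.1) and the choice of $n_m$, we can replace $\mathcal Be_\phi(Y^m_s)\,ds$ by $e_\phi(Y^m_s)\,d\langle\Lambda^m_s,\phi_1+\phi_2\rangle$, with an error that tends to $0$ in $L^1$. All terms are uniformly integrable, and $L$ is continuous. Passing to the limit gives (1.2) in the filtration generated by $(X,L)$.

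*Condition* (i). Fix $\phi$ as in Section 2.3. By (2.6), for $t\in[t_0,T]$,

$$\mathbb E\,\Delta_{\varepsilon',\varepsilon_m}(Y^m_t)\le\mathbb E\,Q_\tau\Delta_{\varepsilon',\varepsilon_m}(Y^m_{t-\tau})+2\sup_{\varepsilon''>0}\mathbb E[k_{\varepsilon''}(Y^m_t+G_t)-k_{\varepsilon''}(Y^m_t)].$$

The last term is small for small $\tau$, by Lemma 6.1. For fixed $\tau$, the first term on the right tends to $0$ as $m\to\infty$ and $\varepsilon'\to0$. To see this, use Lemma 2.3 on $\{\|Z_{t-\tau}\|\le R\}$, use (2.2) on the complement, and let $R\to\infty$. The interval $[0,t_0]$ is controlled by (6.1). Thus

$$\lim_{\varepsilon'\to0}\limsup_{m\to\infty}\mathbb E\int_0^T\Delta_{\varepsilon',\varepsilon_m}(Y^m_s)\,ds=0.$$

For fixed $\varepsilon'$, $\int_0^t\langle K_{\varepsilon'}(Y_s),\phi\rangle ds$ is a continuous function of the path. Fatou's lemma now gives (1.1), with convergence in $L^1$, for bounded Lipschitz $\phi$. Convergence in probability for these test functions implies weak convergence in probability, so (1.1) holds for all bounded continuous $\phi$.

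Finally, suppose that $L=0$ a.s. Then $X_s$ has the law of $Z_s$, by Lemma 3.1. The $L^1$ convergence just proved gives $0=\int_0^tk_{2s}(\mu)\,ds$, so $\mu^1=0$ or $\mu^2=0$. $\square$

PROOF OF THEOREM 1.3. Couple the processes $Y^m$ and $\widetilde Y^m$, started from $\mu$ and $\nu$, by using the same clock. At time $0$ and after each ring, split the two states into their componentwise minimum and two remainders. Let these three pieces evolve as independent free processes, the first being shared.

The remainders have constant mean mass between rings. Together with Lemma 4.1(a), this gives $\mathbb E\|Y^m_t-\widetilde Y^m_t\|\le\|\mu-\nu\|$. The coupling also preserves $\preceq$.

The total variation norm is lower semicontinuous, and $\preceq$ is closed. Both properties therefore pass to a joint limit point, first at continuity times and then at all times by right continuity. Undoing the normalization of Section 2 gives the weights in the statement. $\square$

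**7. High dimensions and the equation $\Delta u=u^{1+\beta}$.** Assume that (1.3) fails, say $d\ge2+2/\beta_2$. Write $\beta=\beta_2$, $\psi=\psi_2$ and $V_t=V^2_t$. We use two classical facts about nonnegative solutions of $\Delta f=\psi(f)$.

- The Keller–Osserman bound: a solution in a domain $O$ is at most $C\operatorname{dist}(\cdot,\partial O)^{-2/\beta}$.
- The theorem of Brezis and Véron [2]: since $1+\beta\ge d/(d-2)$, a solution in a punctured ball extends to a solution in the ball.

Together, they show that the only nonnegative solution in $\mathbb R^d\setminus\{0\}$ is $0$.

PROOF OF THEOREM 1.2(b). Let $X$ be a solution with $\|X_0\|\le R$. We first claim that

$$x\in\operatorname{supp}(X^2_s)\quad\text{for }L\text{-almost every }(s,x),\text{ a.s.}\tag{7.1}$$

Let $\phi\ge0$ be smooth, with $\{\phi>0\}$ an open ball. Apply (1.2) to $(0,a\phi)$ and drop the term containing $\psi$. This gives

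$$\mathbb E\int_0^Te^{-a\langle X^2_s,\phi\rangle}d\langle L_s,\phi\rangle\le\frac1a+\frac12\mathbb E\int_0^Te^{-a\langle X^2_s,\phi\rangle}\langle X^2_s,|\Delta\phi|\rangle\,ds.$$

The right-hand side tends to $0$ as $a\to\infty$, because $\Delta\phi$ vanishes where $\phi$ does. So $d\langle L_s,\phi\rangle$ does not charge the times at which $\langle X^2_s,\phi\rangle=0$. Using a countable base of balls proves (7.1).

Let $f=f_{\rho,a}$ be the continuous function, with values in $[0,a]$, that equals $a$ on $\overline B(0,\rho)$ and solves $\Delta f=\psi(f)$ outside this ball. As $a\uparrow\infty$, it increases to a function $f_\rho$ that is finite outside the ball. As $\rho\downarrow0$, $f_\rho$ decreases to a solution in $\mathbb R^d\setminus\{0\}$, hence to $0$.

By Jensen's inequality, $w_u=P_uV_uf$ satisfies

$$\partial_uw=\Delta w-P_u\psi(V_uf)\le\Delta w-\psi(w).$$

Also $w_0=f$ and $w\le a$. The maximum principle outside the ball gives $P_uV_uf\le f$. Since $\frac12\Delta f\le\psi(f)$ outside the ball, it also gives $V_uf\le f$.

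Define

$$h(\nu,x)=1-e^{-\langle\nu,f(\cdot-x)\rangle},\qquad\Psi(\mu)=\langle\mu^1,h(\mu^2,\cdot)\rangle.$$

The function $\Psi$ is nonnegative, continuous and increasing. For a Brownian motion $\xi$ started from $x$ and independent of $Z^2$, (2.3) and Jensen's inequality give

$$D^1Q_u\Psi(\mu,x)=\mathbb E\,h(Z^2_u,\xi_u)\le1-e^{-\langle\mu^2,P_uV_uf(\cdot-x)\rangle}\le h(\mu^2,x).$$

Integrating against $\mu^1$ shows that $Q_u\Psi\le\Psi$.

Apply the inequality form of (3.1) to $F=Q_\tau\Psi$ on each interval $[t_0+i\tau,t_0+(i+1)\tau]$. Since $Q_{2\tau}\Psi\le Q_\tau\Psi$, these inequalities telescope. As $u\to0$, $D^1Q_u\Psi(\mu,x)\to h(\mu^2,x)$, and $D^2Q_u\Psi\ge0$. Letting $\tau\to0$ and using Fatou's lemma and (3.2), we obtain

$$\begin{aligned}\mathbb E\int_{t_0}^\infty\int h(X^2_s,x)\,L(ds,dx)&\le\mathbb E\,Q_{t_0}\Psi(X_0)\\&\le\mathbb E\iint P_{t_0}\big(f_\rho\wedge v_2(t_0)\big)(y-x)\,X^1_0(dx)X^2_0(dy).\end{aligned}$$

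The last step uses $V_{t_0}f\le f\wedge v_2(t_0)$.

Let $a\to\infty$. By (7.1), the left-hand side increases to $\mathbb E\,L([t_0,\infty)\times\mathbb R^d)$. The right-hand side tends to $0$ as $\rho\to0$, by dominated convergence. Since $t_0>0$ is arbitrary and $L$ is continuous, $L=0$.

Lemma 3.1 now gives $\mathbb EF(X_t)=\mathbb E\,Q_tF(X_0)$ for $F\in\mathcal D$. The last argument of Section 5 shows that $X$ is the free process. This proves Theorem 1.2(b) and completes the proof of Theorem 1.1. $\square$

## APPENDIX

PROOF OF LEMMA 4.1. The vector field in (4.1) is a continuous quadratic map on the Banach space of pairs of finite signed measures, so its flow is smooth. For $\mu\in\mathbf M$,

$$\mu^j_t=e^{-a^j_t}\mu^j,\qquad a^j_t=\int_0^tP_\varepsilon\mu^{j'}_s\,ds.$$

The solution therefore stays in $\mathbf M$, decreases, and exists for all $t\ge0$. This gives the two bounds on $(A\mu)^j$.

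For fixed $s$, the functions $p_\varepsilon(x-\cdot)e^{-a^{j'}_s}$, $x\in\mathbb R^d$, form a bounded equicontinuous family. Gronwall's lemma then shows that weak convergence of the initial values implies uniform convergence of the exponents $a^j_t$. Hence $A$ is continuous.

The linearization of (4.1) is

$$\frac d{dt}\eta^j=-(P_\varepsilon\mu^{j'}_t)\,\eta^j-(P_\varepsilon\eta^{j'})\,\mu^j_t.$$

In the variables $(\eta^1,-\eta^2)$, this is the forward equation of a Markov jump process on $\{1,2\}\times\mathbb R^d$. That process jumps from $(j,x)$ to $(j',dy)$ at rate $p_\varepsilon(x-y)\mu^{j'}_t(dy)$. Thus, up to this change of sign, the derivative $A'(\mu)$ is a Markov kernel. It has norm at most $1$ and preserves $\preceq$. Integrating along segments in $\mathbf M$ proves (a).

Starting from $(j,x)$, the process jumps before time $1/n$ with probability at most $P_\varepsilon\mu^{j'}(x)/n$. This bound is unchanged if $\mu$ is replaced by $\mu+\theta\eta^{(j)}$. Integrating over $\theta\in[0,1]$ proves (b).

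The second derivative of the flow in directions $\eta,\tilde\eta$ solves the same linear equation, with initial value $0$ and a source of norm at most $2p_\varepsilon(0)\|\eta\|\|\tilde\eta\|$. Hence

$$\|A'(\mu)-A'(\nu)\|\le\frac2np_\varepsilon(0)\|\mu-\nu\|,$$

and (c) follows from the chain rule.

Finally, (4.1) gives

$$\|\mu-A\mu\|\le\frac2nk_\varepsilon(\mu),\qquad\big\|n(\mu-A\mu)-(K^1_\varepsilon(\mu),K^2_\varepsilon(\mu))\big\|\le\frac{C(\varepsilon)}n\|\mu\|^3.$$

The first inequality yields $|\mathcal RG|\le4[G]_1k_\varepsilon$. The two together, with Taylor's formula, yield the other bound in (d). $\square$
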